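\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1cm]{caption}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\wmax}{w_{\max}}
\newcommand{\pmax}{p_{\max}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}

\title{Short Certificates for Subset Sum and Knapsack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does \emph{subset sum} have certificates, checkable in polynomial time, whose length is polynomial in the bit length of a single input number, however many items there are? This question was raised by Drucker, Nederlof and Santhanam [ESA'16] and studied by W{\l}odarczyk [ISAAC'24]. We answer it affirmatively, also for the optimization versions. With $\wmax$ the largest weight and $\pmax$ the largest profit, we obtain:
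\begin{itemize}
\item Certificates of $O(\log^4\wmax)$ bits for \emph{subset sum}. The best previous bound known to us is the folklore $\wmax^{\varepsilon}$, for any fixed $\varepsilon>0$.
\item Certificates of $\polylog(\min\{\wmax,\pmax\})$ bits for \emph{0-1 knapsack}, and of $\poly(m,\log\Delta)$ bits for \emph{bounded integer programs} with $m$ equations, coefficients of absolute value at most $\Delta$, and an arbitrary linear objective.
\end{itemize}
\end{abstract}

\section{Introduction}

An instance of \emph{subset sum} consists of weights $w_1,\dots,w_n\in\Z^+$ and a target $t$, and a solution is a set $S\subseteq[n]$ with $\sum_{i\in S}w_i=t$. In \emph{0-1 knapsack} each item also has a profit $p_i\in\Z^+$, and we look for the most profitable set whose weight is at most a given capacity. We write $\wmax$ and $\pmax$ for the largest weight and profit. Throughout, $n$, $\wmax$ and $\pmax$ are at least $2$, and for subset sum $\wmax\le t$.

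We say that a problem has \emph{certificates of $\ell$ bits} if there is a deterministic polynomial-time \emph{decoder} with the following property: for every feasible instance, some string of at most $\ell$ bits is decoded to a solution, and to an optimal one if there is an objective. A verifier runs the decoder and checks the output, so no string can make it accept a no-instance. For knapsack, what is certified is that a given profit can be reached.

Bellman's dynamic program~\cite{Bel} solves subset sum in time $2^{O(\log t)}\poly(n)$. For many problems, a running time of the form $2^{\poly(k)}\poly(n)$ can be had by trying all certificates of $\poly(k)$ bits. Harnik and Naor~\cite{HN} began a classification of problems by certificate length, and Drucker, Nederlof and Santhanam~\cite{DNS} asked whether subset sum has certificates of $\polylog t$ bits. W{\l}odarczyk~\cite{Wlo} showed that the question is equivalent to several others, including whether feasibility of 0-1 integer programs with $m$ constraints has certificates of $\poly(m)$ bits. He also gave evidence that the answer is negative for subset sum in permutation groups.

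Table~\ref{tab} lists the bounds we are aware of. If $n\ge\wmax^{\varepsilon}$, the dynamic program takes polynomial time and no certificate is needed. Otherwise the solution itself has fewer than $\wmax^{\varepsilon}$ bits. A polylogarithmic bound was known when items may be reused without limit, because some solution then uses only $O(\log t)$ different items~\cite{ES,Wlo}. That argument fails in the 0-1 case, where every solution may contain half of the items.

\begin{table}[!htbp]\centering
\begin{tabular}{|c|c|c|}
\hline
Certificate length & References & Problem\\
\hline
$n$ & trivial & subset sum, 0-1 knapsack\\
\hline
$\wmax^{\varepsilon}$, any fixed $\varepsilon>0$ & folklore, via \cite{Bel} & subset sum, 0-1 knapsack\\
\hline
$O(\log^2 t)$ & \cite{ES,Wlo} & unbounded subset sum\\
\hline
$O(\log^4\wmax)$ & \textbf{new} & subset sum\\
\hline
$\polylog(\min\{\wmax,\pmax\})$ & \textbf{new} & 0-1 knapsack\\
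\hline
$\poly(m,\log\Delta)$ & \textbf{new} & bounded integer programming\\
\hline
\end{tabular}
\caption{Lengths in bits of certificates that can be checked in polynomial time.}
\label{tab}
\end{table}

\paragraph{Remark on related work.}
Some optimal knapsack solution differs from the greedy solution in $O(\wmax)$ items~\cite{EW,PRW}. He and Xu~\cite{HX} confined the difference to an explicit set of $\tO(\wmax)$ items. Their proof is a \emph{robust exchange argument}. It sets aside a collection of base weights, each with so many spare copies that the unknown optimum cannot use them all up, and then applies a theorem of Erd\H{o}s and Graham~\cite{EG} to trade other items for bases.

Our general theorem is built on this idea, with two changes. First, the spare copies of a base are no longer items of the same weight. They are disjoint small sets of items with a signed sum equal to the base, and polylogarithmically many bases suffice. Second, linear programming duality, applied in the coordinates given by the bases, takes the place of Erd\H{o}s--Graham.

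Subset sum was recently solved in time almost linear in $n+\wmax$, by Jin and Mao~\cite{JM} and by Chen, Mao and Zhang~\cite{CMZ}. These algorithms do not answer our question, since a decoder has only $\poly(n,\log\wmax)$ time. Conversely, our certificates do not give faster algorithms.

\paragraph{The voting lemma.}
Both of our certificates describe a solution as the outcome of a vote. Let $X$ be a finite set, partitioned into \emph{classes}, with a sign $\sigma_i\in\{\pm1\}$ for each $i\in X$. For 0-1 problems, $X$ is the set of items, the classes are singletons, and $\sigma_i=-1$ exactly for the items of a fixed solution. Moving item $i$ into or out of that solution, which we call \emph{flipping} $i$, then changes the weight by $\sigma_iw_i$.

A \emph{test} is a function $h:X\to[-1,1]$. Its \emph{score} under a distribution $\mu$ on $X$ is $\sum_i\mu_i\sigma_ih(i)$. We call $\mu$ \emph{$D$-spread} if every class has mass at most $1/D$. The next lemma is the standard minimax form of boosting~\cite{Fre,Imp}; Moran and Yehudayoff~\cite{MY} used the same argument for sample compression.

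\begin{lemma}\label{lem:vote}
Let $D$ be a positive integer, let $\gamma\in(0,1]$, and let $\mathcal H$ be a finite family of tests. Suppose that under every $D$-spread distribution some test in $\mathcal H$ has score at least $\gamma$. Then there are $h_1,\dots,h_T\in\mathcal H$, with $T=\lceil 8\gamma^{-2}\ln(2|X|)\rceil$, such that
\[
\sigma_i\cdot\frac1T\sum_{j=1}^Th_j(i)\ge\frac\gamma2
\]
for all $i$ outside fewer than $D$ exceptional classes.
\end{lemma}

\begin{proof}
We may assume that there are at least $D$ classes, so the $D$-spread distributions form a nonempty polytope. By the minimax theorem, there is a random test $h$ whose expected score is at least $\gamma$ under all of them. Call $i$ \emph{bad} if $\sigma_i\E[h(i)]<\gamma$. Fewer than $D$ classes contain a bad element, since otherwise a uniform distribution on $D$ bad elements would be $D$-spread. Draw $T$ independent copies of $h$. By Hoeffding's inequality~\cite{Hoe}, an element that is not bad violates the claimed bound with probability at most $e^{-T\gamma^2/8}\le1/(2|X|)$. A union bound finishes the proof.
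\end{proof}

\paragraph{Overview of our results.}
It remains to find tests that have short descriptions and beat random guessing.
\begin{itemize}
\item For subset sum (Section~\ref{sec:ss}), sine waves suffice. The proof looks at the partial sums of a random sample of flips, and shows that if every sine wave scores badly, then the solution can be made lexicographically smaller.
\item For knapsack (Section~\ref{sec:knap}), the profits can be arbitrarily long, and we use tests that generalize the greedy comparison of profit to weight. The robust exchange argument shows that one of them scores well. Thus an optimal solution differs in only polylogarithmically many items from a vote among polylogarithmically many greedy rules.
\end{itemize}

\section{Subset Sum with $O(\log^4\wmax)$ Bits}\label{sec:ss}

Let $S^*$ be the solution whose indicator vector is lexicographically smallest, and define the signs $\sigma_i$ from it. The intuition is as follows. Flip a small random sample of items. If the resulting change in weight were distributed almost symmetrically, then $0$ would be about its most likely value. This would produce many exchanges that preserve the weight, and one of them would make $S^*$ smaller. So the change is asymmetric, which means that one of its Fourier coefficients has a noticeable imaginary part. That imaginary part is the score of a sine wave.

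Put $q=1+\sum_iw_i$. Our tests are the constant function $1$ and the functions
\[
h_{\theta,j}(i)=\begin{cases}\sin(2\pi\theta w_i/q)&\text{if }i\ge j,\\0&\text{otherwise,}\end{cases}
\qquad\theta\in\Z_q,\ j\in[n].
\]
Each is described by $O(\log q)$ bits. Set $K=\lceil5\ln q\rceil$, $D=16K^2$ and $\gamma=1/(4K)$. The decoder is Algorithm~\ref{alg}.

\begin{algorithm}[!htbp]
\caption{Decoder for subset sum}\label{alg}
\begin{algorithmic}[1]
\State Read tests $h_1,\dots,h_T$ and a set $E\subseteq[n]$ from the certificate, and set $S=\emptyset$.
\For{$i=1,\dots,n$}
\State Compute $\frac1T\sum_jh_j(i)$ with additive error at most $\gamma/4$.
\If{the result is negative} add $i$ to $S$.
\EndIf
\EndFor
\State Return the symmetric difference of $S$ and $E$.
\end{algorithmic}
\end{algorithm}

Counting subset sums by Fourier inversion is classical; see for example~\cite{AF}. Here we only need to control the arguments of the Fourier coefficients, and not their absolute values.

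\begin{lemma}\label{lem:sine}
Under every $D$-spread distribution $\mu$ on the items, one of the tests above has score at least $\gamma$.
\end{lemma}

\begin{proof}
Suppose that all scores are below $\gamma$. The constant test has score $1-2\mu(S^*)$, so $\mu(S^*)>1/3$. Since $h_{-\theta,j}=-h_{\theta,j}$, the score of each $h_{\theta,j}$ lies in $(-\gamma,\gamma)$.

Sample each item $i$ independently with probability $\rho_i=K\mu_i\le1/(16K)$, and note that $\sum_i\rho_i^2\le1/16$. Let $Y_j$ be the sum of $\sigma_iw_i$ over the sampled items $i\ge j$, and let $P_j=\Pr[Y_j=0]$. In particular, $P_{n+1}=1$. The Fourier coefficients of $Y_j$ modulo $q$ are
\[
\phi_j(\theta)=\E\bigl[e^{2\pi\mathrm i\theta Y_j/q}\bigr]=\prod_{i\ge j}(1+\zeta_i),
\qquad\zeta_i=\rho_i\bigl(e^{2\pi\mathrm i\theta\sigma_iw_i/q}-1\bigr).
\]
We have $|\zeta_i|\le2\rho_i\le1/2$, and hence $|\log(1+\zeta_i)-\zeta_i|\le|\zeta_i|^2\le4\rho_i^2$. Moreover, $\sum_{i\ge j}\operatorname{Im}\zeta_i$ is $K$ times the score of $h_{\theta,j}$. Therefore
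\[
|\arg\phi_j(\theta)|\le K\gamma+4\sum_i\rho_i^2\le\frac12 .
\]
As $\cos(1/2)>6/7$, this gives $|\phi_j(\theta)|\le\frac76\operatorname{Re}\phi_j(\theta)$ for all $\theta$ and $j$.

Since $|Y_j|<q$, Fourier inversion gives $P_j=\frac1q\sum_\theta\operatorname{Re}\phi_j(\theta)$. All terms are nonnegative and $\phi_j(0)=1$. So for every integer $s$,
\begin{equation}\label{eq:mode}
P_j\ge\frac1q
\qquad\text{and}\qquad
\Pr[Y_j=s]\le\frac1q\sum_\theta|\phi_j(\theta)|\le\frac76P_j .
\end{equation}

Now condition on whether item $j$ is sampled:
\[
P_j=(1-\rho_j)P_{j+1}+\rho_j\Pr[Y_{j+1}=-\sigma_jw_j].
\]
If $j\in S^*$, the last probability is zero. Otherwise we could flip $j$ and some later items, and obtain a lexicographically smaller solution. So $P_j=(1-\rho_j)P_{j+1}$ in this case. If $j\notin S^*$, then $P_j\le(1+\rho_j/6)P_{j+1}$ by~\eqref{eq:mode}. Multiplying over all $j$,
\[
P_1\le\exp\Bigl(-K\mu(S^*)+\frac K6\bigl(1-\mu(S^*)\bigr)\Bigr)\le e^{-2K/9}<\frac1q,
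\]
which contradicts~\eqref{eq:mode}.
\end{proof}

Lemma~\ref{lem:vote} now gives $T=O(\log^2q\log n)$ tests for which the loop of Algorithm~\ref{alg} misclassifies fewer than $D=O(\log^2q)$ items. We list those items in $E$. The certificate has $O(\log^3q\log n)$ bits, and decoding takes $n\polylog q$ time. If $n\le\wmax$, then $\log q=O(\log\wmax)$. If $n>\wmax$, the decoder ignores the certificate and runs the dynamic program, which takes polynomial time. This answers the question of~\cite{DNS,Wlo}.

\begin{theorem}\label{thm:ss}
Subset sum has certificates of $O(\log^4\wmax)$ bits, and hence of $O(\log^4t)$ bits.
\end{theorem}

\noindent Guessing the certificate, or turning the verifier into a circuit, gives two consequences.

\begin{theorem}
A randomized polynomial-time algorithm finds a solution of any feasible subset sum instance with probability $2^{-O(\log^4\wmax)}$. Moreover, subset sum reduces in polynomial time to satisfiability of a Boolean circuit with $O(\log^4\wmax)$ inputs.
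\end{theorem}

\section{Knapsack with Polylogarithmically Many Bits}\label{sec:knap}

With profits, we can no longer pick the solution that suits us. Nor can we treat the profit as a second weight, because it may have too many bits. Instead we return to the greedy algorithm, which decides item $i$ by the sign of $p_i-\lambda w_i$ for a threshold $\lambda$. The threshold can be named by pointing at one item, however long the profits are. We generalize this by writing each weight as a short integer combination of a few \emph{bases}, and using one threshold per base.

Fix a list of items with nonzero integer weights $w_i$ and integer profits $p_i$, both of either sign. Let $k\ge2$ be an integer with $2^{k-1}>\sum_i|w_i|$. A \emph{representation} of an item $b$ is a set $R$ of other items such that $w_b=\sum_{i\in R}\pm w_i$ for some choice of signs. A set of items is \emph{dissociated} if its subsets have distinct weights, or equivalently, if none of its items has a representation inside it. By counting subset sums, a dissociated set has fewer than $k$ items. If $B$ is a maximal dissociated subset of a set $J$, then every item of $J\setminus B$ has a representation inside $B$.

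\paragraph{Greedy rules.}
Finding a representation inside $B$ is itself a subset sum problem. The decoder can afford to find a slightly longer combination, given some advice. This is a case of the closest vector problem with preprocessing, for which polynomial approximation factors are known~\cite{LLS,DRS}. We include a proof. It uses Banaszczyk's transference theorem~\cite{Ban}: if $\Lambda$ is a lattice of rank $r$ and every nonzero vector of its dual $\Lambda^*$ has length at least $\delta$, then $\Lambda$ contains $r$ linearly independent vectors of length at most $r/\delta$.

\begin{lemma}\label{lem:lift}
For every nonempty set $B$ of fewer than $k$ items there is an advice string of $k^{O(1)}$ bits with the following property. Given the advice and an item $i$, in $k^{O(1)}$ time we either fail or find $z_i\in\Z^B$ with
\[
\sum_{b\in B}z_{i,b}\,w_b=w_i\qquad\text{and}\qquad\|z_i\|_\infty\le2k^3.
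\]
We do not fail if $i\in B$ or if $i$ has a representation inside $B$.
\end{lemma}

\begin{proof}
The output can be checked, so assume that the equation has a solution $z^*\in\{0,\pm1\}^B$. Then $\|z^*\|_2<k$. Let $\Lambda=\{x\in\Z^B:\sum_bx_bw_b=0\}$. The extended Euclidean algorithm finds some $z\in z^*+\Lambda$. We shrink $\Lambda$ while keeping this invariant.

Suppose that a shortest nonzero vector $y\in\Lambda^*$ has length below $1/(2k)$. Since $y$ is primitive, there is $x\in\Lambda$ with $\langle y,x\rangle=1$. Put $y$ and $x$ in the advice. We have $|\langle y,z^*\rangle|<1/2$, so the integer $a=\langle y,z-z^*\rangle$ is the integer nearest to $\langle y,z\rangle$, and we can compute it. Replace $z$ by $z-ax$ and $\Lambda$ by $\Lambda\cap y^\perp$, and repeat.

After fewer than $k$ rounds, either $\Lambda=\{0\}$ or the transference theorem gives a basis of the linear span of $\Lambda$ that consists of vectors of $\Lambda$ of length at most $2k^2$. Put this basis in the advice. Expand the projection of $z$ onto the span in this basis, round the coefficients to the nearest integers, and subtract the rounded combination from $z$. The component of $z$ orthogonal to the span equals that of $z^*$. So now $\|z\|_2\le k+k^3\le2k^3$.

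The advice does not depend on $i$. The first lattice has determinant at most $2^k$, and each round multiplies the determinant by $\|y\|_2<1$. All the lattices lie in $\Z^B$, so by Minkowski's second theorem they have bases of $k^{O(1)}$ bits. Each $y$ is then a rational vector of $k^{O(1)}$ bits, and each $x$ can be chosen of that size too.
\end{proof}

A \emph{greedy rule} is specified by a set $B$ with its advice, a sign $s$, and at most $k$ items $j_0,\dots,j_r$. Write $v_i=(z_i,p_i)$ whenever the computation of $z_i$ does not fail. We require $v_{j_0},\dots,v_{j_r}$ to be linearly independent. Let $f$ be the linear function on their span with $f(v_{j_0})=s$ and $f(v_{j_1})=\dots=f(v_{j_r})=0$. The rule is the test
\[
h(i)=\max\{-1,\min\{1,f(v_i)\}\},
\]
with $h(i)=0$ if $z_i$ or $f(v_i)$ is undefined. A rule can be evaluated exactly in polynomial time. It refers to items only by their indices, so it is described by $\ell=k^{O(1)}$ bits, regardless of the profits.

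\paragraph{A structural result for optimal solutions.}
Call a set $I$ of items with signs $\sigma_i$ \emph{stable} if
\begin{enumerate}
\item[(a)] no $R\subseteq I$ has $\sum_{i\in R}\sigma_iw_i=0$ and $\sum_{i\in R}\sigma_ip_i>0$, and
\item[(b)] distinct subsets $R\subseteq I$ have distinct values of $\sum_{i\in R}\sigma_ip_i$.
\end{enumerate}
Condition (a) says that no exchange improves the solution, and (b) will come from breaking ties. We show that on every large stable set, some greedy rule beats random guessing.

\begin{theorem}\label{thm:structure}
Let $M\ge30k^6$ be an integer, and let $I$ be a stable set of $3k^3M$ items. Then some greedy rule $h$ satisfies $\sum_{i\in I}\sigma_ih(i)\ge M/2$.
\end{theorem}

The proof needs bases with many spare copies. In~\cite{HX} these come from repeated weights, which we may not have at all. The next lemma provides a substitute after few deletions. The use of disjoint sets with related sums as interchangeable parts goes back at least to Erd\H{o}s and S\'ark\"ozy~\cite{ESa}.

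\begin{lemma}\label{lem:core}
For every integer $H\ge1$, every set $I$ of items has a subset $J$ with $|I\setminus J|\le Hk^2$ such that every item of $J$ has $H$ pairwise disjoint representations inside $J$, each of size less than $k$.
\end{lemma}

\begin{proof}
Start with $J=I$. While some $b\in J$ violates the condition, take a maximal family of disjoint representations of $b$ inside $J$ of size less than $k$, let $U_b$ be their union, and delete $b$. Note that $|U_b|+1\le Hk$.

Scan the deleted items in order of deletion, and select each one unless it lies in $U_b$ for a previously selected $b$. If more than $Hk^2$ items were deleted, we select at least $k$. The first $k$ of them are not dissociated, so some nonempty subset has a signed sum equal to zero. Let $b$ be the first deleted item of that subset. The others form a representation of $b$ of size less than $k$. They were present when $b$ was deleted, and they avoid $U_b$. This contradicts the maximality of the family.
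\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Apply Lemma~\ref{lem:core} with $H=2kM$. The resulting set $J$ has at least $k^3M$ items. Let $B$ be a maximal dissociated subset of $J$, and put $d=|B|$, so that $1\le d<k$. Fix the advice of Lemma~\ref{lem:lift} for $B$. Let $I'$ be the set of items of $I$ on which the computation of $z_i$ does not fail. Then $J\subseteq I'$. For $i\in I'$ put $u_i=\sigma_i(z_i,p_i)\in\Z^{d+1}$, and let $e=(0,\dots,0,1)$.

\medskip\noindent\emph{Step 1: spanning sets.}
We remove disjoint sets $A_1,\dots,A_M$ from $I'$, one after another. Each time, among the remaining vectors $u_i$ we choose a basis of their span that has maximum volume (a barycentric spanner~\cite{AK}). Each set has at most $d+1\le k$ items, so we do not run out. By Cramer's rule, if $i\in I'$ lies in none of these sets, then for every $a\in[M]$,
\begin{equation}\label{eq:spanner}
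u_i\text{ is a combination of }\{u_j:j\in A_a\}\text{ with coefficients in }[-1,1].
\end{equation}

\medskip\noindent\emph{Step 2: spare copies.}
Put $L=2k^4$. For each $b\in B$ we choose $2L+k$ representations inside $J$ of size less than $k$, which we call the \emph{copies} of $b$. We require all copies of all bases to be disjoint from each other and from $A_1,\dots,A_M$. The copies contain at most $k^2(2L+k)\le5k^6$ items in total. At each choice we therefore have to avoid at most $kM+5k^6<H$ items, and one of the $H$ disjoint representations of $b$ does so.

Give each copy $R$ the vector $(\sum_{i\in R}z_i,\,1)\bmod2$ in $\mathbb F_2^{d+1}$. The sum of these vectors over all copies of $b$ is also the sum of at most $d+1\le k$ of them. Discard those copies. Now $b$ has an even number $2L_b\ge2L$ of copies, and the sum of $z_i$ over their items is even in every coordinate. Let $G$ be the set of items in the remaining copies of all bases, and let $F=I'\setminus G$. Then $4k^4\le|G|\le5k^6$.

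Split each copy $R$ of $b$ into $R^+$ and $R^-$, according to whether the sign of $i$ in the representation agrees with $\sigma_i$. Then
\begin{equation}\label{eq:switch}
\sum_{i\in R^\pm}\sigma_iw_i=\frac12\sum_{i\in R}\sigma_iw_i\pm\frac{w_b}2 .
\end{equation}
So flipping $R^+$ instead of $R^-$ adds exactly $w_b$ to the weight.

The sums $\sum\sigma_iz_i$ over subsets of $G$ take at most $(21k^9)^k<2^{|G|}$ values. Two different subsets thus have the same sum, and by (b) their profits differ. Hence $e$ lies in the span of $\{u_i:i\in G\}$. By~\eqref{eq:spanner}, that span is contained in $V=\operatorname{span}\{u_i:i\in F\}$.

\medskip\noindent\emph{Step 3: the exchange.}
Define
\[
\mathcal Z=\Bigl\{\sum_{i\in F}y_iu_i:\ y\in[0,1]^F\Bigr\},
\qquad g=-\frac12\sum_{i\in G}u_i .
\]
We claim that $g+\varepsilon e\notin\mathcal Z$ for every $\varepsilon>0$. Otherwise there is $y\in[0,1]^F$ with
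\begin{equation}\label{eq:lp}
\sum_{i\in F}y_iu_i+\frac12\sum_{i\in G}u_i=\varepsilon e .
\end{equation}
Taking a vertex of the set of solutions, we may assume that at most $d+1\le k$ entries of $y$ are fractional. Round these at random to get $Y\in\{0,1\}^F$ with $\E[Y]=y$. By~\eqref{eq:lp},
\[
Z:=\sum_{i\in F}Y_i\sigma_iz_i+\frac12\sum_{i\in G}\sigma_iz_i=\sum_{i\in F}(Y_i-y_i)\sigma_iz_i .
\]
The first expression shows that $Z$ is integral, by the parity condition of Step 2. The second shows that $\E[Z]=0$ and $\|Z\|_\infty\le k\cdot2k^3=L$.

Flip the items $i\in F$ with $Y_i=1$. For each $b\in B$, choose $L_b-Z_b$ of its $2L_b$ copies uniformly at random. Flip $R^+$ in the chosen copies and $R^-$ in the others. By~\eqref{eq:switch}, the weight changes by
\[
\sum_{i\in F}Y_i\sigma_iw_i+\frac12\sum_{i\in G}\sigma_iw_i-\sum_{b\in B}Z_bw_b .
\]
This is always $0$, because $\sum_bz_{i,b}w_b=w_i$ for every $i\in I'$. Since $\E[Z]=0$, each item of $G$ is flipped with probability $1/2$. By the last coordinate of~\eqref{eq:lp}, the expected change in profit is then $\varepsilon>0$. Some outcome violates (a), which proves the claim.

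\medskip\noindent\emph{Step 4: the rule.}
The zonotope $\mathcal Z$ is full-dimensional in $V$, and the points $g+\varepsilon e$ lie in $V$. As $\mathcal Z$ has finitely many facets, a single facet inequality is violated by $g+\varepsilon e$ for arbitrarily small $\varepsilon$. That is, there is a linear function $f$ on $V$ with $f(g+\varepsilon e)<\min_{\mathcal Z}f\le0$ for these $\varepsilon$. Every facet of a zonotope is parallel to a hyperplane spanned by generators. So $f$ vanishes on linearly independent vectors $u_{j_1},\dots,u_{j_r}$, where $r=\dim V-1<k$.

The point $g+\varepsilon e$ lies in the span of $\{u_i:i\in G\}$, so $f$ is not zero on that span. Scale $f$ by a positive number so that $\max_{i\in G}|f(u_i)|=1$, and let $j_0\in G$ attain the maximum. Then $u_{j_0},\dots,u_{j_r}$ is a basis of $V$, and $f$ defines a greedy rule $h$. For $i\in I'$, the number $\sigma_ih(i)$ is $f(u_i)$ truncated to $[-1,1]$. For $i\in I\setminus I'$ it is $0$.

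Letting $\varepsilon\to0$ gives
\[
\sum_{i\in F}\min\{f(u_i),0\}=\min_{\mathcal Z}f\ge f(g)\ge-|G|/2 .
\]
Adding the items of $G$, the negative terms of $\sum_{i\in I}\sigma_ih(i)$ sum to at least $-3|G|/2$. On the other hand, \eqref{eq:spanner} applied to $j_0$ gives $\sum_{j\in A_a}|f(u_j)|\ge1$, and hence $\sum_{j\in A_a}|h(j)|\ge1$, for every $a$. Altogether,
\[
\sum_{i\in I}\sigma_ih(i)\ge\sum_{i\in I}|h(i)|-3|G|\ge M-15k^6\ge M/2 .\qedhere
\]
\end{proof}

\paragraph{The decoder.}
We treat a slightly more general problem. In \emph{multiple-choice knapsack}, $n$ options are partitioned into classes. Each has an integer profit and an integer weight of absolute value at most $\wmax$. We must pick one option from each class so that the total weight equals a given target and the total profit is maximum.

The decoder first keeps, in each class, only one most profitable option of each weight. It replaces the profit $p_\alpha$ of option $\alpha\in[n]$ by $2^np_\alpha+2^{\alpha-1}$. Different solutions now have different profits, and the unique optimum is also optimal for the original profits. For every pair of options $\alpha<\beta$ in a class, it forms an item of weight $w_\beta-w_\alpha\ne0$ and profit $p_\beta-p_\alpha$. For this list of items we can take $k=O(\log(n\wmax))$.

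Let $X$ be the set of pairs that contain an option used by the optimum, partitioned by class. Give the pair $\alpha<\beta$ the sign $+1$ if the optimum uses $\alpha$, and $-1$ if it uses $\beta$. Flipping a pair means switching to its other option. Any set of pairs from distinct classes is stable.

Put $M=96k^6(\ell+1)$, $N=3k^3M$, $D=N^2$ and $\gamma=1/(12k^3)$. Let $\mu$ be a $D$-spread distribution on $X$, and draw $N$ independent samples from it. With probability at least $1-\binom N2/D>1/2$, they come from distinct classes. There are at most $2^\ell$ greedy rules. By Hoeffding's inequality, the probability that the average of $\sigma_ih(i)$ over the sample exceeds the score of $h$ by more than $\gamma$, for some rule $h$, is at most $2^\ell e^{-N\gamma^2/2}<1/2$. So there is a sample that is stable and on which no rule has such an excess. Theorem~\ref{thm:structure} gives a rule whose average on this sample is at least $M/(2N)=2\gamma$. Its score under $\mu$ is therefore at least $\gamma$.

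Lemma~\ref{lem:vote} now gives $k^{O(1)}$ rules whose sum has the correct sign on all of $X$, outside fewer than $D=k^{O(1)}$ classes. The certificate lists these rules, and the optimal option of each exceptional class. In every other class, the decoder compares each pair $\alpha<\beta$, and declares $\alpha$ the winner if the sum of the rules is positive and $\beta$ otherwise. The optimal option wins all its comparisons, and so it is the only option that does. Note that the decoder never uses the target. We have proved the following.

\begin{theorem}\label{thm:mc}
Multiple-choice knapsack, with arbitrary integer profits, has certificates of $\polylog(n\wmax)$ bits.
\end{theorem}

For 0-1 knapsack, make each item a class with options $(0,0)$ and $(w_i,p_i)$, and take the weight of an optimal solution as the target. Alternatively, use the options $(0,0)$ and $(p_i,-w_i)$, with the optimal profit as the target. If $n>\min\{\wmax,\pmax\}$, dynamic programming over weights or over profits takes polynomial time. So the dependence on $n$ can be dropped.

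\begin{theorem}\label{thm:knapsack}
0-1 knapsack has certificates of $\polylog(\min\{\wmax,\pmax\})$ bits.
\end{theorem}

Finally, consider $\max\{c^\top x:Ax=b,\ 0\le x\le u,\ x\in\Z^n\}$, where $A\in\Z^{m\times n}$ has entries of absolute value at most $\Delta\ge2$, and $b,c,u$ are arbitrary integer vectors. We use two results of Eisenbrand and Weismantel~\cite{EW}. If the program is feasible, then every optimal vertex of its linear relaxation is within $\ell_1$-distance $Q=m(2m\Delta+1)^m$ of an optimal integer solution. Moreover, given such a vertex, the program can be solved with $n(m\Delta)^{O(m^2)}$ arithmetic operations.

If $n\ge(m\Delta)^{m^2}$, their algorithm takes polynomial time. Otherwise $\log n\le m^2\log(m\Delta)$. The decoder then computes an optimal vertex, and restricts each variable to the feasible integer values within $Q$ of it. It writes each variable as its smallest allowed value plus a combination of $O(\log Q)$ 0-1 variables, with multipliers $1,2,4,\dots$ and one remainder. Within these ranges, each coordinate of $Ax$ varies by at most $2n\Delta Q$. Reading the $m$ equations as digits in base $2n\Delta Q+1$ therefore gives a single equation, which for a feasible program has the same solutions. Its coefficients have $\poly(m,\log\Delta)$ bits, and Theorem~\ref{thm:mc} applies.

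\begin{theorem}\label{thm:ip}
Bounded integer programs with $m$ equations, coefficients of absolute value at most $\Delta$, and an arbitrary linear objective have certificates of $\poly(m,\log\Delta)$ bits.
\end{theorem}

We have not tried to optimize the exponents in this section. We also stress that the proofs only show that the certificates exist. Finding one is at least as hard as solving the instance.

\end{document}
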